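\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\bn}{\mathbf n}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\pr}{pr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Tautological classes on spaces of maps]{Tautological classes on spaces of maps from varieties of any dimension}
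\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give generators and relations for the rational Chow groups of the space of maps from a projective variety $Y\subset\PP^s$ to a smooth complete intersection $X$, in a range of codimensions that grows linearly with the degree of the maps. The dimension of $Y$ is arbitrary, and that of $X$ is assumed large in terms of $s$ and the multidegree of $X$. All cycles in this range are kappa classes, and all relations among them are tautological.
\end{abstract}
\maketitle

\section*{Introduction}

A cycle on a variety $X$ gives cycles on any space of maps to $X$: pull it back by the universal map and integrate over the source. These are the kappa classes. For genus zero stable maps to flag varieties of type $A$, Oprea showed that such classes and the boundary strata account for all cycles \cite{Op}. Musta\c t\u a and Musta\c t\u a found relations among them for every target, and proved that these are complete for $\PP^n$ \cite{MM}. They asked for which other targets all classes are tautological. The question makes sense for a source of any dimension. For maps between projective spaces the Chow ring was computed by Pandharipande \cite{Pan}.

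This paper answers both questions, on generators and on relations, in a stable range for all smooth complete intersections $X$ of low degree. Let $Y\subset\PP^s$ be a connected projective variety, possibly singular or reducible. Let $M_e$ be the space of maps $Y\to X$ under which $\cO_X(1)$ pulls back to $\cO_Y(e)$. Assume that $\dim X$ exceeds a constant depending only on $s$ and the multidegree of $X$. Theorem \ref{main} says that for $e\geq C(k+1)$, with $C$ independent of $k$, the group $A^k(M_e)$ is spanned by the kappa classes of cycles on the powers of $Y\times X$, and that four evident types of relations generate all others. For smooth $Y$ of dimension $r$, with any very ample polarization, one may take $s=2r+1$.

For fixed $X$ the theorem reaches every codimension. It is therefore not a Lefschetz theorem: the groups contain classes that do not come from maps to the ambient space (Example \ref{example}). For $Y=\PP^r$ the groups are independent of $e$ in the stable range. For $Y=\PP^1$ the main relation is the decomposition formula (2.4) of \cite{MM}. We work with a fixed source, and do not treat the boundary of the stable map space.

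Rational curves on these targets have been much studied. The results concern dimension and irreducibility \cite{HRS, BV, BVY}, cohomology \cite{BS}, and classes in the Grothendieck ring \cite{BB}; see also \cite{Bu}. Their stable homotopy type was recently determined for all rationally connected targets \cite{St}. Sources of higher dimension are considered in \cite{BY, Mi}. To our knowledge none of this work determines Chow groups, which are not controlled by point counts or by topology. We claim no novelty for the dimension statements that occur along the way.

The proof is a circle method for cycles, modelled on \cite{BS, BB}. Two steps have to be replaced. Weyl differencing is not available in Chow groups. We use instead linear spaces on which the phase is affine, adapting an idea of Paranjape \cite{Par} and Esnault, Levine and Viehweg \cite{ELV}. Next, in higher dimension the denominators of the arcs are finite subschemes of $Y$, and their Hilbert schemes are too large to be summed over. We avoid them by treating one pencil of hyperplanes at a time and summing exactly over numerators. The shape of the presentation is suggested by Haefliger's model of a mapping space \cite{Ha} and by the chiral homology of commutative algebras \cite{BD}.

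\section{Definition of tautological classes}

\begin{notation}
We work over $\CC$, and all Chow groups have rational coefficients. Let $V$ be a vector space of dimension $N$. Let $X\subset\PP(V)$ be a smooth complete intersection of dimension $n$, defined by forms $F=(F_1,\dots,F_t)$ of degrees $d_1,\dots,d_t\geq2$. Let $S=\CC[x_0,\dots,x_s]$ with $s\geq 1$, and let $Y\subset\PP^s$ be closed, reduced and connected, with ideal $I_Y$. The hyperplane classes of $X$ and $Y$ are $h$ and $\ell$. We say that $N$ is \emph{large} if it exceeds a constant depending only on $s,d_1,\dots,d_t$.
\end{notation}

The space $M_e=M_e(Y,X)$ is the subscheme of $\PP(V\otimes H^0(\cO_Y(e)))$ of nowhere vanishing sections $f$ with $F(f)=0$. Let $H$ be its hyperplane class. In the cases considered $M_e$ will have pure dimension, and we write $A^k(M_e)=A_{\dim M_e-k}(M_e)$.

\begin{definition}
The graph of the universal map gives regular embeddings $\Gamma_i:M_e\times Y^i\to M_e\times(Y\times X)^i$, for $i\geq0$. The \emph{kappa class} of $z\in A_{ni-k}((Y\times X)^i)$ is
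$$\kappa_i(z)=\pr_{*}\Gamma_i^!([M_e]\times z)\in A^k(M_e).$$
\end{definition}

All powers of $Y\times X$ are used because Chow groups have no K\"unneth formula.

\begin{definition}
Let $K=K_e(Y,X)$ be the graded $\QQ[H]$-module generated by symbols $[z]_i$, linear in $z\in A_*((Y\times X)^i)$ and of degree $ni-\dim z$, with the following relations.
\begin{enumerate}
\item[(R1)] $[z]_i$ is invariant under permutations of the $i$ factors.
\item[(R2)] $[z\times X]_{i+1}=[\pr_*z]_i$ for $z\in A_*((Y\times X)^i\times Y)$.
\item[(R3)] $[\delta_{Y*}z]_{i+1}=[\delta_X^!z]_i$ for $z\in A_*((Y\times X)^i\times X)$ and $i\geq 1$. Here $\delta_Y$ repeats the last coordinate in $Y$, and $\delta_X$ repeats the last coordinate in $X$.
\item[(R4)] $[(h_i-e\ell_i)z]_i=H[z]_i$ for $i\geq1$, where $h_i$ and $\ell_i$ come from the last factor.
\end{enumerate}
We call $i$ the \emph{level} of the symbol.
\end{definition}

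The kappa classes satisfy these relations. The third says that a map takes equal values at equal points, and the fourth that the universal map pulls $h$ back to $H+e\ell$. We obtain homomorphisms
$$\kappa:K^k\to A^k(M_e).$$

\begin{lemma}\label{level}
If $N$ is large, then $K^k$ is spanned by multiples of symbols of level at most $k$.
\end{lemma}

\begin{proof}
For large $N$ we have $A_j(X)=\QQ$ for $j\leq s$ \cite{Par, ELV}. By the generalized decomposition of the diagonal \cite[Theorem 10.29]{Vo},
$$\Delta_X=\sum_{j\leq s}h^{n-j}\times a_j+\Delta',$$
where $a_j\in A^j(X)$ and $\Delta'$ is supported on $X\times X'$, with $X'$ closed of codimension greater than $s$. Applying this correspondence to $h^j$ shows that $a_j$ is a multiple of $h^j$. Hence, for any scheme $T$, the group $A_*(T\times X)$ is spanned by products $z\times h^j$ and classes supported on $T\times X'$.

Apply this to each factor $X$ in turn. A symbol with $h^j$ in one factor has its level lowered by (R1), (R4) and (R2). The remaining classes are supported on $(Y\times X')^i$, of dimension at most $(n-1)i$. A class contributing to $K^k$ has dimension at least $ni-k$, so these vanish if $i>k$.
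\end{proof}

\section{Structure of the minor arcs}

We first need a substitute for exponential sums. Let $T$ be a quasi-projective scheme over a field containing $\CC$, with a function $w$, and let $T_0=w^{-1}(0)$. On higher Chow groups, indexed by dimension, there are refined Gysin maps
$$w^!:\CH_{j+1}(T,b)\to\CH_j(T_0,b).$$
They commute with proper pushforward, flat pullback and other Gysin maps, and up to sign with the boundary maps of localization sequences \cite{Bl, DJK}.

\begin{definition}
Let $E_j(T)$ be the cokernel of $w^!:A_{j+1}(T)\to A_j(T_0)$. We say that $T$ is \emph{trivial above $a$} if $w^!$ is bijective for all $j>a$ and all $b$. A scheme over $T$ is given the pullback of $w$.
\end{definition}

\begin{lemma}\label{formal}
\begin{enumerate}
\item[(i)] $T$ is trivial above $\dim T$. If $T=T_0\times\Aff^1$ and $w$ is the projection, then $T$ is trivial above every $a$.
\item[(ii)] Let $T'\subset T$ be closed, with complement $U$. If two of $T'$, $T$, $U$ are trivial above $a$, so is the third. If $U$ is trivial above $a$, then $E_j(T')\cong E_j(T)$ for $j>a$.
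\item[(iii)] If all geometric fibers of $T\to P$ are trivial above $a$, then $T$ is trivial above $a+\dim P$.
\item[(iv)] Let $I\subset T\times\PP^c$ be the zero scheme of $c$ sections of positive powers of $\cO(1)$. If $I$ is trivial above $a$, so is $T$.
\item[(v)] If $T'\to T$ is proper and surjective, then $E_j(T)$ is the coequalizer of $E_j(T'\times_TT')\rightrightarrows E_j(T')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from dimension and from homotopy invariance. The first assertion of (ii) is the five lemma, and surjectivity in the second is clear. Suppose that $z\in A_j(T'_0)$ becomes $w^!x$ on $T_0$. Then $x$ vanishes on $U$, so it comes from $T'$. After subtracting, $z$ is the boundary of a class in $\CH_j(U_0,1)$. That class is in the image of $w^!$, hence so is $z$.

For (iii), triviality descends from an algebraic closure by taking Galois invariants. The higher Chow groups of a generic fiber are the limits of those over open subsets of the base, with $j$ shifted by the dimension of the base. Now use localization and noetherian induction.

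In (iv), pull back to $T\times\PP^c$, apply the Gysin map of the sections, and push forward. This is multiplication by the product of the degrees. So $w^!$ on $T$ is a retract of $w^!$ on $I$. Part (v) holds for rational Chow groups \cite{Ki}, and passes to cokernels.
\end{proof}

If $\Gm$ acts on $T$ preserving $w$, we define equivariant groups $E_j$ by mixed spaces \cite{EG}. These fiber over projective spaces with fiber $T$. By (iii), the isomorphism in (ii) therefore holds equivariantly whenever $T'$ is invariant.

The next lemma plays the role of the orthogonality of characters. It is a version of the Cayley trick; compare \cite{KL}. It too holds equivariantly.

\begin{lemma}\label{linear}
Let $\Phi$ be a section of a vector bundle $\cB$ of rank $b$ on $T$, with zero scheme $Q$. Give the total space $\cB^\vee$ the function $w(\alpha)=\alpha(\Phi)$. Then $\cB^\vee$ is trivial above $\dim Q+b$, and $(-1)^b$ times pullback is an isomorphism
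$$A_j(Q)\cong E_{j+b}(\cB^\vee),$$
compatible with proper pushforward in $T$. If $\cB'$ is a quotient bundle of $\cB$, with zero scheme $Q'\supset Q$, then pushforward along $\cB'^\vee\subset\cB^\vee$ corresponds to the localized top Chern class $\Phi^!:A_*(Q')\to A_*(Q)$ of the kernel.
\end{lemma}

\begin{proof}
Away from $Q$ the function $w$ is locally a coordinate on the fibers. Over $Q$ both $w$ and $w^!$ vanish. So the first assertions follow from Lemma \ref{formal} (i) and (ii).

For the last one, we may pass to a flag bundle and assume that the kernel has rank one. It suffices to treat the fundamental class when $T=Q'$ is integral. Then $w$ is the product of $\Phi$ and an equation of $\cB'^\vee$. Thus $w^![\cB^\vee]$ is the sum of $[\cB'^\vee]$ and the pullback of $\Phi^![T]$, and this sum is zero in $E_*(\cB^\vee)$.
\end{proof}

\begin{notation}
Put $A=V\otimes S_e$ and $B=\bigoplus_\nu S_{d_\nu e}$. On $A\times B^\vee$ we use the function $w(f,\alpha)=\alpha(F(f))$. For $0\leq m\leq e/2$ put $G=(V\otimes S_{e-m})^4$. For $f\in A$ and $g=(g_1,\dots,g_4)\in G$, expand
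$$F\Big(f+\sum_{a=1}^4u_ag_a\Big)=\sum_J\Psi_J(f,g)\,u^J .$$
The constant term is $F(f)$. The coefficient of $u_a$ is written $\Psi_a$, and lies in $B'=\bigoplus_\nu S_{d_\nu e-m}$. Let $\Psi=(\Psi_J)$ be the resulting map
$$\Psi: A\times G\to\bigoplus_\nu\bigoplus_{|J|\leq d_\nu}S_{d_\nu e-|J|m}.$$
\end{notation}

\begin{proposition}\label{flat}
If $N$ is large, then for all $e\geq1$ and $m\leq e/2$ the map $\Psi$ is flat, and its target has dimension less than $\dim G-4N$.
\end{proposition}

\begin{proof}
The coordinates of $\Psi$ are homogeneous. For flatness it suffices to show that their common zero locus has the expected codimension. We degenerate them to a sparse system.

Put $e_0=e$ and $e_a=e-m$ for $a\geq1$. Call a pair $v=(a,\bn)$ a \emph{vertex} if $\bn$ is the exponent vector of a monomial of degree $e_a$. Let $\xi_v\in V$ be the coefficient of this monomial in $f$ (for $a=0$) or in $g_a$. Introduce indeterminates $\tau_v$. A coordinate of $\Psi$ is the sum of the coefficients, in $F_\nu(\sum\tau_v\xi_v)$, of the monomials $\prod_i\tau_{(a_i,\bn_i)}$ with a given multiset $\{a_i\}$ and a given sum $\bn=\sum\bn_i$.

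Give $(a,\bn)$ the weight $\|\bn\|^2/e_a$, and keep in each coordinate only the monomials of least weight. The new system is a limit of rescalings of the old one. By semicontinuity it suffices to bound the dimension of its zero locus.

Put $z=\bn/\sum e_{a_i}$. Up to a constant, the weight of the monomial above is
$$\sum_i\|\bn_i-e_{a_i}z\|^2/e_{a_i}.$$
The matrix with rows $e_{a_i}z$ has integer row and column sums, so its entries can be rounded up or down without changing these sums. Hence a monomial of least weight satisfies $\|\bn_i-e_{a_i}z\|^2\leq2d_\nu(s+1)$ for all $i$. It follows that each new equation involves a bounded number of vertices, and that each vertex occurs in a bounded number of equations. The bounds depend only on $s$ and the degrees.

Order the vertices, and assign each equation to the last vertex occurring in its monomials. Let $\sigma_v$ consist of $v$ and the vertices in the equations assigned to $v$. There are constants $C_1,C_2$, depending only on $s$ and the degrees, such that at most $C_1$ equations are assigned to each vertex, and each $\sigma_v$ meets $\sigma_{v'}$ for at most $C_2$ vertices $v'$. At a given point, call $v$ \emph{bad} if the equations assigned to $v$ have dependent differentials with respect to $\xi_v$.

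We claim that the locus in $V^{\sigma_v}$ where $v$ is bad has codimension at least $N-t-C_1$. Consider the variety of pairs $([c],\xi)$, where $c$ is a nonzero linear relation among these differentials at $\xi$. It is invariant under scaling $\xi$ with weight $1$ and the coefficients of the equations of degree $d$ with weight $1-d$. So each component contains a point $([c],0)$.

Intersect the component with the $N$-dimensional space $\{[c]\}\times\{(\epsilon_{v'}\xi)_{v'}:\xi\in V\}$, for general scalars $\epsilon_{v'}$. There the relation reads
$$\sum_\nu c_\nu\Big(\tau_v\big(\textstyle\sum\epsilon_{v'}\tau_{v'}\big)^{d_\nu-1}\Big)\,dF_\nu(\xi)=0,$$
where $c_\nu$ is the functional on forms in $\tau$ determined by $c$. Distinct equations coming from $F_\nu$ use disjoint sets of monomials, and each uses a multiple of $\tau_v$. Since powers of linear forms span, the scalars in this sum are not all zero. The cone where the $dF_\nu$ are dependent meets $\{F=0\}$ only at the origin, so it has dimension at most $t$. Thus every component has codimension at least $N-t$. Forgetting $[c]$ proves the claim.

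Now consider the zeros with a given set of bad vertices. Choose a maximal set of bad vertices whose sets $\sigma_v$ are disjoint, and let $b$ be its size. Discard the equations assigned to each $v'$ for which $\sigma_{v'}$ meets a chosen set. This loses at most $bC_1C_2$ equations. The vertices that keep their equations are not bad, and lie outside the chosen sets.

Choose first the coordinates in the chosen sets, and then the others in order. The first step imposes at least $b(N-t-C_1)$ conditions. Afterwards each remaining equation imposes one condition, by the Jacobian criterion. So the codimension is the expected one if $N\geq t+C_1+C_1C_2$.

Finally, there are at most $C_1(2^s+4)\dim S_{e-m}$ equations, while $\dim G-4N\geq2N\dim S_{e-m}$.
\end{proof}

From now on $N$ is large. In the next two lemmas we work over an algebraically closed extension of $\CC$. A \emph{linear set} in $B^\vee$ is a locally closed subset that is a finite Boolean combination of linear subspaces. A subspace $\Pi\subset B'$ is \emph{detected} by $\alpha\in B^\vee$ if for every nonzero $P\in\Pi$ there is $\lambda\in S_m$ with $\alpha(\lambda P)\neq0$. For a point $y\in\PP^s$, let $A_y$ and $G_y$ be the subspaces of sections vanishing at $y$. We also allow $y=\emptyset$, with $A_\emptyset=A$ and $G_\emptyset=G$.

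\begin{lemma}\label{directions}
Let $\Sigma$ be a linear set all of whose points detect the same subspace $\Pi$. Then $A_y\times\Sigma$ is trivial above $\dim A+4N-4\dim\Pi$.
\end{lemma}

\begin{proof}
Call this number $a$. Let $c$ be the number of linear conditions on $\Psi$ expressed by
$$\Psi_J=0\quad(|J|\geq2),\qquad\Psi_1,\dots,\Psi_4\in\Pi.$$
By Proposition \ref{flat} we may choose a general subspace $\PP^c\subset\PP(G_y)$. Let $I\subset A_y\times\PP^c$ be defined by these conditions. They have positive degree in $g$, so by Lemma \ref{formal} (iv) it suffices to treat $I\times\Sigma$. Let $I'\subset I$ be the locus $\Psi_1=\dots=\Psi_4=0$.

On $I$ we have $F(f+\sum u_ig_i)=F(f)+\sum u_i\Psi_i$. Hence for $\lambda\in S_m$ the translation $f\mapsto f+\lambda g_i$ preserves $I$ and the $\Psi_j$, and it adds $\alpha(\lambda\Psi_i)$ to $w$. At each point of $(I\setminus I')\times\Sigma$ one of the quantities $\alpha(\lambda\Psi_i)$ is nonzero, with $\lambda$ in a fixed basis. Stratify by the first of these that is nonzero, and by the first nonzero coordinate of $g$. Each stratum has an action of the additive group that translates $w$. So it is of the form $T_0\times\Aff^1$, and is trivial above $a$.

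It remains to treat $I'\times\Sigma$. Choose a finite family of subspaces $W\subset B^\vee$, containing $B^\vee$ and closed under intersection, of which $\Sigma$ is a Boolean combination. In $A\times G$, the equations of $I'$ together with $F(f)\in W^\perp$ define a locus of codimension $c+4\dim\Pi+\dim W$, by flatness. Since $G_y$ has codimension at most $4N$ in $G$, and $\PP^c$ is general in $\PP(G_y)$, we get
$$\dim\{(f,g)\in I':F(f)\in W^\perp\}\leq a-\dim W.$$
By Lemma \ref{linear}, each $I'\times W$ is trivial above $a$. By induction and Lemma \ref{formal} (ii), the same is true after removing from $W$ the smaller members of the family. The set $\Sigma$ is a union of such strata.
\end{proof}

Fix two of the coordinates of $\PP^s$ and call them $x,x'$. A functional $\beta$ on binary forms of degree $b$ in $x,x'$ is \emph{supported} on a nonzero binary form $q$ if it kills all multiples of $q$. We use Sylvester's observation:
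\begin{equation}\label{gcd}
\text{if $q,q'$ are supports of $\beta$ and $\deg q+\deg q'\leq b+1$, so is $\gcd(q,q')$.}
\end{equation}
It holds because coprime binary forms of degrees $i,i'$ generate all forms of degree at least $i+i'-1$.

Sorting by $\nu$ and by monomials in the other coordinates, write $B=\bigoplus B_j$, where $B_j$ is a copy of the binary forms of some degree $b_j$. Accordingly $\alpha=(\alpha_j)$, and $B'$ is the sum of the spaces of forms of degrees $b_j-m$. Call $j$ \emph{long} if $b_j\geq2m$. Let $Z(x,x';m)\subset B^\vee$ be the closed set of those $\alpha$ whose long components have a common support of degree $m$.

By \eqref{gcd}, these components then have a smallest common support $q$, which divides all others of degree at most $m$. On the stratum where $\deg q$ is fixed, $\alpha\mapsto[q]$ is a morphism. Its fibers are linear sets: the long components must be supported on $q$, and not all on one proper divisor of $q$.

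\begin{lemma}\label{pencil}
The complement of $Z(x,x';m)$ has a finite stratification with the following property. Each stratum maps to a variety of dimension $m$, and each geometric fiber is stratified by linear sets $\Sigma$, all of whose points detect a common subspace $\Pi$ of dimension at least $(m+1)/2$.
\end{lemma}

\begin{proof}
We follow the Berlekamp--Massey algorithm up to its first failure. Order the long indices. Let $j_0$ be the first for which the $\alpha_j$ with $j\leq j_0$ have no common support of degree $m$. Let $q_1$ be the smallest common support of the earlier components. Put $\mu=\deg q_1$ and $\mu'=m-\mu$.

The functional $\alpha_{j_0}(q_1\,\cdot\,)$ has no support of degree $\mu'$. Let $p$ be the largest integer such that
$$\beta=\alpha_{j_0}(q_1x'^{\,p}\,\cdot\,)$$
has none. Then $\beta$ is a functional on forms of degree $b=b_{j_0}-\mu-p$, and $b\geq2\mu'$ by counting equations. By maximality $\beta$ is supported on $x'q_2$ for some $q_2$ of degree $\mu'$. The form $q_2$ is unique up to a scalar, since one more linear condition would make it a support of $\beta$.

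Stratify by $(j_0,\mu,p)$ and map each stratum to $\PP^\mu\times\PP^{\mu'}$ by $(q_1,q_2)$. By \eqref{gcd}, a fiber is given by two conditions. The earlier components are supported on $q_1$ and not all on one proper divisor of it, and $\beta$ is supported on $x'q_2$ and on no proper divisor. So each fiber is a linear set. We find detected subspaces of dimensions $\mu'+1$ and $\mu$, and take the larger.

For the first, choose a complement to the multiples of $x'q_2$ among the forms of degree $b-\mu'$. It has dimension $\mu'+1$. Multiply it by $x'^{\,p}$ and place it in component $j_0$ of $B'$. Suppose that $\alpha(\lambda x'^{\,p}P)=0$ for all binary forms $\lambda$ of degree $m$. Taking $\lambda$ divisible by $q_1$, we see that a nonzero $P$ is a support of $\beta$. By \eqref{gcd} it is divisible by $x'q_2$. So this subspace is detected on the whole fiber.

For the second, factor $q_1=\prod\eta^{\mu_\eta}$ into powers of distinct linear forms. Let $j(\eta)<j_0$ be the first long index such that $\alpha_{j(\eta)}$ is not supported on $q_1/\eta$. Stratify the fiber by these indices. The strata are linear sets.

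In component $j(\eta)$ of $B'$, let $\Pi_\eta$ be a complement to the multiples of $q_1$ among the multiples of $q_1/\eta^{\mu_\eta}$. It has dimension $\mu_\eta$, because $j(\eta)$ is long. Let $P_\eta\in\Pi_\eta$, and suppose that $\alpha(\lambda\sum P_\eta)=0$ for all binary forms $\lambda$ of degree $m$. The functional $\lambda\mapsto\alpha(\lambda P_\eta)$ is supported on $\eta^{\mu_\eta}$. Since $\mu\leq m$, each of these functionals vanishes separately. So a nonzero $P_\eta$ is a support of $\alpha_{j(\eta)}$, and by \eqref{gcd} it is divisible by $\eta^{\mu_\eta}$, hence by $q_1$. Therefore all $P_\eta$ vanish, and $\sum\Pi_\eta$ is a detected subspace of dimension $\mu$.
\end{proof}

\begin{notation}
Let $B_Y=\bigoplus_\nu(S/I_Y)_{d_\nu e}$, so that $B_Y^\vee\subset B^\vee$. Number the pairs of coordinates by $l=1,\dots,\binom{s+1}2$, and put $\gamma=2^{\binom{s+1}{2}}$. Let $Z^{(l)}$ be the set $Z(x,x';2^{l-1}m)$ for the $l$-th pair. The \emph{major arcs} are the closed set
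$$Z_m=B_Y^\vee\cap\bigcap_lZ^{(l)}.$$
Let $A'=\{(y,f)\in Y\times A:f(y)=0\}$. The group $\Gm$ acts on $V$ with weight one, on the summands of $B$ with weights $d_\nu$, and dually on $B^\vee$. It preserves $w$ and $Z_m$.
\end{notation}

\begin{proposition}\label{minor}
Let $m\geq k+4N+s$, $e\geq\gamma m$ and $j=\dim A-k$. Then the pushforward maps
$$E_j(A\times Z_m)\to E_j(A\times B_Y^\vee),\qquad E_j(A'\times Z_m)\to E_j(A'\times B_Y^\vee)$$
are isomorphisms, both ordinarily and equivariantly.
\end{proposition}

\begin{proof}
Put $m_l=2^{l-1}m$. Consider the points of $B_Y^\vee$ that lie in $Z^{(1)},\dots,Z^{(l-1)}$ and not in $Z^{(l)}$. Record their smallest common supports for the first $l-1$ pairs, and apply Lemma \ref{pencil} to the $l$-th pair. We get strata mapping to varieties of dimension at most $m_1+\dots+m_l=2m_l-m$. The geometric fibers are stratified by linear sets $\Sigma$. By Lemma \ref{directions}, used with $m_l$ in place of $m$, each $A_y\times\Sigma$ is trivial above $\dim A+4N-2m_l-2$.

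By Lemma \ref{formal} (iii), both $A\times(B_Y^\vee\setminus Z_m)$ and $A'\times(B_Y^\vee\setminus Z_m)$ are trivial above $\dim A+4N+s-m-2$. This number is less than $j$, so Lemma \ref{formal} (ii) applies.
\end{proof}

\section{Generators and relations}

The major arcs depend only on the restriction of a map to finite subschemes of $Y$. We first show how a cycle on a space of such restrictions gives an element of $K$. In this section the Chow groups and groups $E_j$ of all schemes with a $\Gm$-action are equivariant.

Let $\cX\subset V\otimes\cO_Y(e)$ be the bundle of nonzero vectors on the cone over $X$. It is smooth over $Y$. Since $\cX^i$ is a $\Gm^i$-torsor over $(Y\times X)^i$,
$$A_*(\cX^i)=A_*((Y\times X)^i)[H]\big/(h_a-e\ell_a-H)_{1\leq a\leq i}.$$
By (R4), this group maps to $K$.

For a projective scheme $T$ and a tuple $y=(y_1,\dots,y_i):T\to Y^i$, put $\cX_y=\cX^i\times_{Y^i}T$. Pushforward gives
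$$\rho_y:A_*(\cX_y)\to A_*(\cX^i)\to K.$$
By (R1), $\rho_y$ does not depend on the order of the tuple. By (R2), it is unchanged if we add an entry to $y$ and pull back the cycle. By (R3), if two entries are equal, it is unchanged if we drop one and restrict the cycle to the diagonal.

A \emph{family} will mean a subscheme $\cD\subset Y\times T$, finite and flat over a reduced projective scheme $T$. Let $J(\cD)\to T$ be the scheme of sections of $\cX$ over the fibers of $\cD$. It is smooth over $T$. A tuple $y$ of sections of $\cD$ gives a map $ev_y:J(\cD)\to\cX_y$ of smooth $T$-schemes, and hence a Gysin map $ev_y^!$.

\begin{lemma}\label{jets}
The group $A_*(J(\cD))$ is spanned by pushforwards of classes $ev_y^!z$ from projective base changes of $T$. There are unique homomorphisms $\rho_\cD:A_*(J(\cD))\to K$ that commute with these pushforwards and satisfy $\rho_\cD\,ev_y^!=\rho_y$. If $\cD\subset\cD'$, they commute with pullback along the smooth map $J(\cD')\to J(\cD)$.
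\end{lemma}

\begin{proof}
Suppose first that sections $y_1,\dots,y_i$ cover $\cD$ as a set. For a partition $\pi$ of $\{1,\dots,i\}$, let $T_\pi\subset T$ be the closed set where the sections in each block agree. Let $y_\pi$ be the resulting shorter tuple on $T_\pi$. Let $\partial$ be the union of the $T_{\pi'}$ with $\pi'$ strictly coarser than $\pi$.

Over $T_\pi\setminus\partial$, the map $ev_{y_\pi}$ is smooth with affine spaces as fibers. So it induces isomorphisms on higher Chow groups there. Comparing localization sequences gives a pushout square
$$\begin{array}{ccc}
A_*(\cX_{y_\pi}|_\partial)&\longrightarrow&A_*(\cX_{y_\pi})\\
\downarrow&&\downarrow\\
A_*(J(\cD)|_\partial)&\longrightarrow&A_*(J(\cD)|_{T_\pi}).
\end{array}$$
This proves the spanning statement by induction on the number of blocks.

We define $\rho_\cD$ over $T_\pi$ by the same induction. The maps already defined over the $T_{\pi'}$ agree on their intersections, which are again of this form. By the Mayer--Vietoris sequence for a closed cover they define a map on the lower left group. On the upper right group we use $\rho_{y_\pi}$. The two agree on the upper left group, because over $T_{\pi'}$ the map $ev_{y_\pi}$ is $ev_{y_{\pi'}}$ followed by a diagonal.

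Evaluating on the generators $ev_{y_\pi}^!z$, we see that the construction commutes with projective base change, and is unchanged if sections are added to the tuple. So it is independent of the covering tuple, and $\rho_\cD\,ev_y^!=\rho_y$ for every tuple $y$ of sections.

In general $\cD$ is covered by sections after a finite surjective base change $T'\to T$, obtained by ordering the points of its fibers. By the independence just proved, the two maps obtained over $T'\times_TT'$ agree. So $\rho_\cD$ descends to $T$ by \cite{Ki}. The last assertion is clear on the generators.
\end{proof}

Call a subscheme $D\subset Y$ \emph{$\delta$-small} if, for each pair of coordinates, it lies on the zero scheme of a nonzero binary form of degree $\delta$ in that pair. Such a scheme is finite, since each ratio of coordinates takes finitely many values on it. A point is $1$-small. The union of a $\delta$-small and a $\delta'$-small scheme is $(\delta+\delta')$-small.

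We need the usual regularity bound. If an ideal $\mathfrak a\subset S$ is generated in degrees at most $\delta$ and defines a finite scheme $D$, then
\begin{equation}\label{reg}
(S/\mathfrak a)_b\cong H^0(\cO_D(b))\qquad\text{for }b\geq(s+1)\delta.
\end{equation}
Indeed, the Koszul complex of a basis of $\mathfrak a_\delta$ is exact off $D$, and its first $s+2$ terms have no higher cohomology after twisting by $\cO(b)$.

In particular a $\delta$-small scheme imposes independent conditions in these degrees. The $\delta$-small schemes have bounded length, and they form a closed subset $T_\delta$ of the Hilbert scheme of $Y$. Let $\cD_\delta$ be the family over $T_\delta$.

\begin{theorem}\label{main}
For all $s$ and $d_1,\dots,d_t$ there is an integer $n_0$ with the following property. Let $X$ be a smooth complete intersection of multidegree $(d_1,\dots,d_t)$ and dimension at least $n_0$. Let $Y\subset\PP^s$ be closed, reduced and connected. Then there is a constant $C$ such that
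$$\kappa:K^k_e(Y,X)\to A^k(M_e(Y,X))$$
is an isomorphism for all $k\geq0$ and all $e\geq C(k+1)$.
\end{theorem}

\begin{proof}
Let $m_0$ be the maximum of $k+4N+s$ and the degrees of a fixed set of generators of $I_Y$. Put $m=\gamma m_0+1$ and $\delta=\gamma m$. Assume that $e\geq2(s+1)\delta$ and that $S_e\to H^0(\cO_Y(e))$ is onto. Both conditions follow from a bound $e\geq C(k+1)$. We write $E$ for $E_{\dim A-k}$.

Let $Q=\{f\in A:F(f)|_Y=0\}$. By Proposition \ref{flat} it is a complete intersection of codimension $\dim B_Y$. Let $Q^\circ\subset Q$ be the open set of those $f$ with no zero on $Y$. Then $Q^\circ/\Gm$ is a vector bundle over $M_e$. Lemma \ref{linear} and Proposition \ref{minor} give
\begin{equation}\label{chain}
E(A\times Z_m)\cong E(A\times B_Y^\vee)\cong A^k(Q)\twoheadrightarrow A^k(Q^\circ)=A^k(M_e).
\end{equation}

\smallskip
\emph{Local classes.} Let $\cD$ be a family of $2\delta$-small schemes over $T$. The functionals that factor through restriction to the fibers of $\cD$ form a subbundle $W(\cD)\subset T\times B_Y^\vee$. By Lemma \ref{linear}, $E(A\times W(\cD))$ is a Chow group of
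$$Q(\cD)=\{(\tau,f)\in T\times A:F(f)|_{\cD_\tau}=0\}.$$
Let $Q^\circ(\cD)$ be the open subset where $f$ has no zero on $\cD_\tau$. By \eqref{reg} it is an affine bundle over $J(\cD)$. Restricting to it and applying Lemma \ref{jets} gives a map, again written
$$\rho_\cD:E(A\times W(\cD))\to K^k.$$

These maps commute with pushforward along projective base changes. They also commute with pushforward along $W(\cD)\subset W(\cD')$ when $\cD\subset\cD'$. Indeed, that pushforward is a localized top Chern class by Lemma \ref{linear}. Both $Q^\circ(\cD)$ and $Q^\circ(\cD')$ are smooth over $T$ of the expected dimension, so it corresponds to pullback along $J(\cD')\to J(\cD)$.

We claim that $\kappa\rho_\cD$ is the map to $A^k(M_e)$ given by pushforward to $A\times B_Y^\vee$ and \eqref{chain}. By Lemma \ref{linear}, the latter is pullback along the regular embedding $T\times Q^\circ\to Q^\circ(\cD)$, followed by pushforward to $Q^\circ$. On a generator $ev_y^!z$ we are therefore pulling $z$ back along $T\times Q^\circ\to\cX_y$. This is the base change of the graph $Y^i\times Q^\circ\to\cX^i$, a morphism of flat $Y^i$-schemes. Since Gysin maps commute with proper pushforward, the result is $\kappa\rho_y(z)$, as claimed.

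\smallskip
\emph{Descent to the major arcs.} Let $Z'\subset B_Y^\vee$ be the image of the proper map $W(\cD_\delta)\to B_Y^\vee$. We show that $\rho_{\cD_\delta}$ factors through $E(A\times Z')$.

By Lemma \ref{formal} (v), we must consider a class on the scheme of quadruples $(f,D_1,D_2,\alpha)$, where $D_1,D_2\in T_\delta$ and $\alpha$ factors through both. Lift it to the proper surjective cover obtained by choosing also $D_3\in T_{2\delta}$ containing $D_1\cup D_2$. Let $\cD^1,\cD^2,\cD^3$ be the three families over the space of such triples. The images of the lifted class in $E(A\times W(\cD^1))$ and $E(A\times W(\cD^2))$ have the same pushforward to $E(A\times W(\cD^3))$. So they have the same image in $K^k$, as required.

Next, $Z_m\subset Z'$. For $\alpha\in Z_m$, let $q_l$ be a common support of degree $2^{l-1}m$ of the long components for the $l$-th pair. Then $\alpha$ kills all multiples of $q_l^2$, since the other components contain no such nonzero multiple. It therefore kills the ideal generated by $I_Y$ and the $q_l^2$. By \eqref{reg} it factors through a $\delta$-small scheme. Conversely, a functional that factors through an $m$-small scheme lies in $Z_m$.

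We now define
$$\rho:A^k(Q)\cong E(A\times Z_m)\to E(A\times Z')\to K^k.$$
By the claim above, $\kappa\rho$ is restriction to $Q^\circ$. Hence $\kappa$ is surjective. Moreover, for a family $\cD$ of $m$-small schemes,
\begin{equation}\label{compat}
\rho_\cD\ \text{ is the composite }\ E(A\times W(\cD))\to A^k(Q)\xrightarrow{\ \rho\ }K^k.
\end{equation}

\smallskip
\emph{Base points.} We show that $\rho$ kills the classes supported on $Q\setminus Q^\circ$. By Lemma \ref{linear} these come from $E(A'\times B_Y^\vee)$. By Proposition \ref{minor} they come from $E(A'\times Z_{m_0})$.

As above, each $\alpha\in Z_{m_0}$ factors through a $\gamma m_0$-small scheme. So for every $y\in Y$ it factors through an $m$-small scheme containing $y$. Let $\cD$ be the family over $\{(y,D):y\in D,\ D\in T_m\}$. By Lemma \ref{formal} (v), our classes are pushed forward from the closed subscheme $A'\times_YW(\cD)$ of $A\times W(\cD)$. The corresponding cycles on $Q(\cD)$ are disjoint from $Q^\circ(\cD)$. They are killed by $\rho_\cD$, and \eqref{compat} gives the assertion. Thus $\rho$ descends to $A^k(M_e)$.

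\smallskip
\emph{Injectivity.} We check that $\rho\kappa$ is the identity. By Lemma \ref{level} it suffices to consider the image in $K^k$ of a class $z\in A_*(\cX^i)$ with $i\leq k$. Let $T$ be the space of tuples $(y_1,\dots,y_i,D)$ with $D\in T_m$ containing all $y_a$, and let $\cD$ be its family. The map $y:T\to Y^i$ is proper and surjective, so $z$ is the pushforward of some $z'\in A_*(\cX_y)$.

Pull $ev_y^!z'$ back to $Q^\circ(\cD)$ and extend it to a class on $Q(\cD)$. Its image under $\rho_\cD$ is the class of $z$ in $K^k$, and its image in $A^k(M_e)$ is $\kappa$ of that class. Now \eqref{compat} finishes the proof.
\end{proof}

\section{Maps from $\PP^r$}

We keep the hypothesis of Theorem \ref{main} on $X$. The presentation depends on $e$ only through (R4), and for a projective space this dependence can be removed.

\begin{corollary}
For $e\geq C(k+1)$, the group $A^k(M_e(\PP^r,X))$ is independent of $e$ up to isomorphism.
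\end{corollary}

\begin{proof}
The ring $A^*((\PP^r\times X)^i)$ is obtained from $A^*(X^i)$ by adjoining classes $\ell_a$ with $\ell_a^{r+1}=0$. For $c\in\QQ^*$, replace each $\ell_a$ by $c\ell_a$ and multiply the symbols of level $i$ by $c^{-ri}$. The classes of a point and of the diagonal of $\PP^r$ have degree $r$ in the $\ell_a$. So this preserves (R1)--(R3), and it changes $e$ to $ce$ in (R4).
\end{proof}

For $r=1$ and $a\in A^*(X)$, the classes $\kappa_1(\PP^1\times a)$ and $\kappa_1(\mathrm{pt}\times a)$ are the classes $k(a)$ and $ev^*a$ of \cite{MM}. Relation (R3) contains the identity
$$k(ab)=k(a)\,ev^*b+k(b)\,ev^*a,$$
which is the restriction of \cite[(2.4)]{MM} to parametrized smooth curves. In the next statement, tautological Chow classes are defined as in \cite{MM}, except that all classes on $X^m$ may be pulled back by the evaluation map.

\begin{corollary}
Let $M_{0,m}(X,e)\subset\ol M_{0,m}(X,e)$ be the locus of maps with smooth source. For all $m\geq0$ and $e\geq C(k+1)$, the group $A^k(M_{0,m}(X,e))$ is spanned by restrictions of tautological classes.
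\end{corollary}

\begin{proof}
The point class of $\PP^1$ is $-\frac12c_1(\omega)$. So the kappa classes on $M_e(\PP^1,X)$ are pullbacks of tautological classes on $M_{0,0}(X,e)$, namely pushforwards of products of evaluation and cotangent classes. The same holds for their multiples by powers of $H=\kappa_1(\mathrm{pt}\times h)$.

For $m\geq3$ the locus is the product of $M_e$ with an open subset of an affine space, and we are done. For $m\leq2$ it is $[M_e/P]$, where $P$ is $PGL_2$, a Borel subgroup, or a torus. The kernel of $A_*([M_e/P])\to A_*(M_e)$ is $A^{>0}(BP)\cdot A_*([M_e/P])$ \cite{Br}. The ring $A^*(BP)$ is generated by $\psi_1$ if $m>0$, and by the pushforward of $c_1(\omega)^3$ if $m=0$. Both are tautological, and we conclude by induction on $k$.
\end{proof}

\begin{example}\label{example}
Let $Y=\PP^r$. Suppose that $n>2r$ is even, and that $a\in A^{n/2}(X)$ has a nonzero primitive cohomology class. Such cycles exist on a Fermat hypersurface, for instance. Define
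$$\varphi:H^*(X,\QQ)\to H^*(Y,\QQ)[u]$$
by $\varphi(h^j)=(e\ell)^j$, and by $\varphi(b)=(a\cdot b)\,u\,\ell^r$ for primitive $b$ of degree $n$. This is a ring homomorphism, because $hb=0$ and the product of two such classes is a multiple of $h^n$.

Send $H$ to zero, and send $[z]_i$ to the integral over $Y^i$ of the class obtained from $z$ by applying $\varphi$ in each factor. This respects (R1)--(R4), so it defines a map $K\to\QQ[u]$. The symbol of $(Y\times a)^i$ goes to $(a\cdot a)^iu^i$, which is nonzero by the Hodge--Riemann relations.

By Theorem \ref{main}, the class $\kappa_i((Y\times a)^i)$, of codimension $i(n/2-r)$, is nonzero for every $i$ once $e$ is large. In contrast, $M_e(Y,\PP(V))$ is an open subset of a projective space that misses a linear subspace of codimension $N$. Its Chow groups vanish in all codimensions $k\geq N$.
\end{example}

\end{document}
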